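# All-loop proof of the correlahedron conjecture for four-point correlation functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The loop integrand of the four-point stress-tensor correlator in planar $\mathcal N=4$ super Yang–Mills is conjectured to be the canonical form of a space of mutually positive lines in twistor space. This has been checked through four loops. We prove it at every loop order, with the integrand defined by its twistor Feynman rules. Each facet of the geometry fibers over configurations of points in a plane, and the fiber is the cone of expansive motions of those points. Pointed pseudo-triangulations then give the facet form as a closed sum over planar graphs. The Feynman diagrams reduce to the same sum when two points become null separated, and a one-parameter shift extends the equality to the whole space.

## I. Introduction

The amplituhedron [1] describes planar amplitudes in $\mathcal N=4$ super Yang–Mills (SYM) as canonical forms [2], and its BCFW triangulation has recently been established at all loops [3]. Much less is known about its off-shell analogue, the correlahedron of Eden, Heslop and Mason [4]. He, Huang and Kuo treated the four-point case as a fibration over the external kinematics. They recovered the correlator through three loops [5], and later at four loops [6]. To our knowledge, even the existence of the canonical form has been open beyond that order. The integrand itself has been bootstrapped from its hidden permutation symmetry [7] through twelve loops [8] and, under further assumptions, thirteen [9].

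In this letter we show that the canonical form exists and equals the integrand at every loop order. The main step is a different fibration. Once we project from a point of twistor space, all mutual positivity conditions become linear in the remaining variables. They define the *expansion cone* of rigidity theory, whose structure was determined by Rote, Santos and Streinu [10]. Combining their theorem with the stretching method of Haas et al. [11], we obtain the form on any facet in closed form. We then derive the same expression from the twistor Feynman rules [12].

## II. The definition

*Geometry.* At $\ell\geq1$ loops take $n=4+\ell$ lines $X_i$ in $\mathbb P^3$, and write $x_{ij}^2=\langle X_iX_j\rangle$. Let $M_n=\mathrm{Gr}(2,4)^n/\mathrm{PGL}(4)$, considered up to birational equivalence. The correlahedron is the image in $M_n$ of the real configurations

$$
\mathcal C_n:\qquad x_{ij}^2>0\quad\text{for all } i\neq j,\quad\text{for some choice of signs of the } X_i. \tag{1}
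$$

We orient it by $\mu=\prod_i d^4X_i/\mathrm{vol\,PGL}(4)$. The $n$-independent normalization of the group volume is fixed in Sec. III.

These are the bracket inequalities of [4, 5], with two differences from [5]. First, we also divide by the $\mathrm{GL}(1)$ that fixes the four external lines. Second, we do not impose $\Delta^2>0$, where $\Delta^2=s^2+t^2+u^2-2(st+tu+us)$ and $s=x_{12}^2x_{34}^2$, $t=x_{14}^2x_{23}^2$, $u=x_{13}^2x_{24}^2$. Supplement E shows that the chamber forms of [5] already include the region $\Delta^2<0$, and that excluding it would spoil their three-loop result.

*Canonical forms.* Loop geometries have internal boundaries, so integer weights must be allowed [13]. We use a formulation by periods, in the spirit of [14]. A *chain* $\sigma$ on a real variety of dimension $d$ is an integer combination of oriented components of $U(\mathbb R)$. Here $U$ is a smooth dense Zariski open set, which we may shrink at will. A rational $d$-form is *logarithmic* if it has at most simple poles on every smooth birational model. A logarithmic form $\Omega(\sigma)$ is the *canonical form* of $\sigma$ if, for small enough $U$,

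$$
\int_\gamma\Omega(\sigma)=(2\pi i)^d\,(\gamma\cdot\sigma)\qquad\text{for every compact $d$-cycle }\gamma\subset U(\mathbb C). \tag{2}
$$

The right side contains the intersection number. The usual rules follow (Supplement A):

- **(R1)** The form is unique, additive in $\sigma$, and birationally invariant.
- **(R2)** It is multiplicative on products, and $\Omega(\mathbb R_+)=dx/x$.
- **(R3)** It vanishes on $\mathbb R\times\sigma'$ for any chain $\sigma'$.
- **(R4)** It commutes with pushforward by dominant, generically finite maps.
- **(R5)** Its residue on a divisor is the canonical form of the boundary on that divisor.

*The integrand.* We take two results from field theory.

- **(F1)** The planar Born-level correlator of four half-BPS operators and $\ell$ Lagrangians equals $R(1,2,3,4)\,stu\,f_n$, up to a constant of the form $ab^n$. Here $R$ is the universal polarization factor. The function $f_n$ is $S_n$ symmetric, and $f_n\prod_{i<j}x_{ij}^2$ is an $\mathrm{SL}(4)$-invariant polynomial of degree $n-5$ in each line. In the standard normalization this polynomial is $1$ at one loop. At two loops it is the sum of the 15 products of the type $x_{12}^2x_{34}^2x_{56}^2$ [7].
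- **(F2)** The same correlator is given by the twistor Feynman rules of [12], which we state in Sec. VI.

**Theorem.** For every $\ell\geq1$, the chain $\mathcal C_n$ has a canonical form, and

$$
\Omega(\mathcal C_n)=f_n\,\mu . \tag{3}
$$

The existence statement does not use (F1) or (F2).

## III. The facet geometry

By permutation symmetry it is enough to study one facet $\mathcal F$, on which two of the lines meet at a point $Z_*$. Call these lines $I$ and $J$, and label the others $1,\dots,N$, with $N=n-2$.

Split twistor space as $\mathbb RZ_*\oplus\mathbb R^3$. A line then has Plücker coordinates $(P,H)$, where $P$ is a three-vector and $H$ is a covector with $H(P)=0$. The bracket is $H(P')+H'(P)$. Lines through $Z_*$ have $P=0$, so $I$ and $J$ are covectors. For the other lines put $P_i=(1,p_i)$ and $H_i(1,p)=\det(p_i-p,v_i)$, with $p_i,v_i\in\mathbb R^2$. Then

$$
x_{ij}^2=r_{ij}(v):=\det(p_i-p_j,\,v_i-v_j),\qquad \langle IX_i\rangle=I(P_i)=:I_i,\qquad \langle JX_i\rangle=J(P_i)=:J_i . \tag{4}
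$$

We write $[ijk]=\det(P_i,P_j,P_k)$.

Choose the frame with $I_i=1$. The remaining symmetries are the affine maps of the $p$-plane, the shifts $v_i\to v_i+b+\kappa p_i$, and positive rescalings of $v$. The facet consists of an arbitrary configuration $p$, together with $v$ and $J$ subject to

$$
r_{ij}(v)>0,\qquad J_i>0 . \tag{5}
$$

After a rotation of each $v_i$ by $90^\circ$, the first condition says that the velocities $v_i$ increase all distances between the points.

The measure is $d^4X_i=d^2p_i\,d^2v_i$, and near $J$ it is proportional to $\langle Jd^2J\rangle\, d^3P\,\delta(J(P))$. Fix $I$ and take the residue at $\langle IJ\rangle=I(P)=0$. One component of $P$ remains. The generator that slides $Z_*$ along $I$ removes it with constant Jacobian. We may therefore normalize the group volume, independently of $n$, so that

$$
\mathrm{Res}\,\frac{\mu}{\langle IJ\rangle}=\nu:=\langle Jd^2J\rangle\,[dp]\,[dv],\qquad [dp]=[abc]^2\prod_{i\neq a,b,c}d^2p_i,\qquad [dv]=\iota_v\iota_p\prod_{i\neq1}d^2v_i . \tag{6}
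$$

In $[dp]$ any three points $a,b,c$ are held fixed. In $[dv]$ we set $v_1=0$ and contract with the vector fields $\delta v_i=v_i$ and $\delta v_i=p_i-p_1$. We orient $\mathcal F$ by $\nu$.

The answer is a sum over graphs. For a simple graph $T$ on $1,\dots,N$ with $2N-3$ edges, define $D_T(p)$ up to sign by

$$
\bigwedge_{e\in T}dr_e=\pm D_T\;\iota_p\prod_{i\ne1}d^2v_i\qquad(p\text{ fixed}). \tag{7}
$$

This is the rigidity determinant, or pure condition, of [15]. Call $T$ *rigid* if $D_T\not\equiv0$. A rigid graph is 2-connected, since otherwise a shift of $v$ could be applied to one part of it alone. In a planar embedding its faces are therefore simple cycles.

A *corner* $(i;j,k)$ of an embedded graph is a pair of edges at $i$ with $ik$ following $ij$ counterclockwise. For a plane graph with counterclockwise outer cycle $o_1,\dots,o_k$, put

$$
\mathrm{PT}_T=\prod_{\text{corners }(i;j,j')}\frac1{[ijj']},\qquad A_T(J)=\sum_{m=2}^{k-1}\frac{[o_1o_mo_{m+1}]}{J_{o_1}J_{o_m}J_{o_{m+1}}} . \tag{8}
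$$

Finally define

$$
\boxed{\;\mathcal R_N=\frac{(-1)^N}{2}\sum_T\frac{D_T^4\;\mathrm{PT}_T\;A_T(I)\,A_T(J)}{\prod_{e\in T}x_e^2}\;} \tag{9}
$$

The sum runs over labelled rigid graphs, together with a combinatorial embedding in the oriented sphere and a choice of outer face. Mirror images contribute equally.

**Proposition 1.** $\Omega(\mathcal F)=\mathcal R_N\,\nu$.

**Proposition 2.** $\lim_{\langle IJ\rangle\to0}\langle IJ\rangle f_n=\mathcal R_N$.

We prove these in Secs. V and VI, and deduce the theorem in Sec. VII.

## IV. One and two loops

We first evaluate (9) in the lowest cases, which will fix the normalization in Proposition 2.

For $N=3$ there are two plane triangles, each with $D_T=\pm[123]$ and $\mathrm{PT}_T=-[123]^{-6}$. Hence

$$
\mathcal R_3=\frac1{x_{12}^2x_{13}^2x_{23}^2\prod_iI_iJ_i}, \tag{10}
$$

which is the residue of $f_5$.

For $N=4$, the graph is $K_4$ with one edge $cd$ removed. Let $a,b$ be the other two vertices. Write $\sum_i\lambda_iP_i=0$, where the $\lambda_i$ are the signed complementary minors. Then $D_T=\pm\lambda_c\lambda_d$ and $D_T^4\,\mathrm{PT}_T=1/(\lambda_a\lambda_b)$.

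For the three choices of outer face, $A_T(I)\prod_iI_i$ equals $\lambda_cI_c$, $\lambda_dI_d$ and $\lambda_aI_a+\lambda_bI_b$, up to signs that cancel against $A_T(J)$. Thus

$$
\mathcal R_4\prod_{i<j}x_{ij}^2\prod_iI_iJ_i=\sum_{c<d}x_{cd}^2\Big(I_aJ_b+I_bJ_a+\frac{\sum_i\lambda_i^2I_iJ_i}{\lambda_a\lambda_b}\Big). \tag{11}
$$

The last term sums to zero, because $\sum_{c<d}\lambda_c\lambda_dx_{cd}^2=\sum_{c,d}\lambda_c\lambda_dH_c(P_d)=0$. What remains are the 12 terms of the two-loop numerator that do not contain $\langle IJ\rangle$.

## V. All loops and pseudo-triangulations

A *pseudo-triangle* is a simple polygon with three convex angles and all other angles reflex. A *pointed pseudo-triangulation* of $p$ divides its convex hull into pseudo-triangles with vertex set $p$, so that every vertex has a reflex angle. It has $2N-3$ edges.

*The fiber.* Theorem 3.1 of [10] states the following. For $p$ in general position there are constants $g_{ij}$ such that $\{r_{ij}(v)\geq g_{ij}\}$, taken modulo shifts, is a simple polyhedron of dimension $2N-3$. The sets of inequalities that are tight at its vertices are exactly the pointed pseudo-triangulations of $p$.

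The normal fan of this polyhedron therefore triangulates the cone spanned by all the $r_{ij}$, with one simplicial cone for each pointed pseudo-triangulation. Apply inclusion–exclusion to this triangulation and pass to dual cones. Duality preserves linear relations among indicator functions of closed convex cones [16]. With $K_S=\{v: r_e(v)\geq0\text{ for }e\in S\}$, we get

$$
\mathbf 1_{K_{\rm all}}=\sum_T\mathbf 1_{K_T}+\sum_S\pm\mathbf 1_{K_S}. \tag{12}
$$

Each $S$ is an intersection of at least two of the $T$. It is thus a proper subset of some $T$, and it contains a hull edge $e_0$. Among the fiber coordinates $r_e/r_{e_0}$, $e\in T$, at least one then ranges over all of $\mathbb R$. By (R3) these terms contribute zero, whatever the set of $p$ over which they occur.

The remaining fibers are simplices. By (7) their forms are

$$
\frac{|D_T|\,[dv]}{\prod_{e\in T}x_e^2}. \tag{13}
$$

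The same argument applies to $J$, using the triangulation of the convex hull by diagonals from $o_1$. It gives simplices whose forms add up to $A_T(J)\langle Jd^2J\rangle$.

*The base.* We now fix $T$ and collect all $p$ for which it is a pointed pseudo-triangulation. A *labelling* $\alpha$ of a rigid plane graph marks one corner at each interior vertex as reflex, leaving exactly three unmarked corners in each inner face $\varphi$. Let $[\varphi]_\alpha=[abc]$ be the bracket of these three corners in counterclockwise order.

Each interior vertex $i$ has barycentric coordinates with respect to the three unmarked corners of the face that contains its reflex corner:

$$
p_i=\sum_jW_{ij}\,p_j . \tag{14}
$$

Let $W_\alpha$ be the square submatrix indexed by the interior vertices. Let $U_{T,\alpha}$ be the space of drawings of $T$ as a pointed pseudo-triangulation with labelling $\alpha$, modulo orientation-preserving affine maps. We orient it by $[dp]$. The following lemmas are proved in Supplements B–D.

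**Lemma 1.** There are signs $\epsilon_\alpha$ such that

$$
D_T=\sum_\alpha\epsilon_\alpha\prod_\varphi[\varphi]_\alpha,\qquad\text{and}\qquad D_T=\epsilon_\alpha\det(1-W_\alpha)\prod_\varphi[\varphi]_\alpha\quad\text{for each }\alpha . \tag{15}
$$

**Lemma 2.** Consider convex $k$-gons with three vertices fixed, and pseudo-triangles with their convex corners $a,b,c$ fixed, all counterclockwise. These two spaces have canonical forms

$$
\frac{A\,[123]^2\prod_{i>3}d^2p_i}{\prod_i[i{-}1\;i\;i{+}1]}\qquad\text{and}\qquad\frac{[abc]^3\prod_{i\neq a,b,c}d^2p_i}{\prod_i\big|[i{-}1\;i\;i{+}1]\big|}. \tag{16}
$$

Here $A$ is twice the area. The absolute values stand for the constant signs that the brackets have on the region.

**Lemma 3.** For every labelling of a rigid plane graph, recording the affine shapes of the outer polygon and of the inner faces is a birational bijection from $U_{T,\alpha}$ onto the product of the spaces in Lemma 2. Moreover, $\det(1-W_\alpha)>0$ on $U_{T,\alpha}$.

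*Proof of Proposition 1.* Differentiating (14) with the outer polygon fixed gives $(1-W_\alpha)\,dp=(dW)\,p$. The right side is the displacement of each reflex vertex when the three convex corners of its face are frozen. The Jacobian of the map in Lemma 3 is therefore $\det(1-W_\alpha)^2$.

Exactly $N$ corners of the drawing are reflex, so the denominators in (16) combine into $(-1)^N\mathrm{PT}_T$. Also $A=A_T(I)$ in our frame. By (R1), (R2) and the second identity in (15),

$$
\Omega(U_{T,\alpha})=(-1)^N\,\mathrm{PT}_T\,A_T(I)\,D_T^2\prod_\varphi[\varphi]_\alpha\;[dp]. \tag{17}
$$

On $U_{T,\alpha}$ we have $|D_T|=\epsilon_\alpha D_T$, by Lemmas 1 and 3. Using ratios of the $r_e$ and of the $J_i$ as fiber coordinates turns each piece of $\mathcal F$ into a product. The pair $(T,\alpha)$ thus contributes

$$
(-1)^N\,\frac{D_T^3\,\mathrm{PT}_T\,A_T(I)A_T(J)}{\prod_{e\in T}x_e^2}\;\epsilon_\alpha\prod_\varphi[\varphi]_\alpha\;\nu . \tag{18}
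$$

By the first identity in (15), the sum over $\alpha$ supplies the fourth power of $D_T$. Orientation-reversing affine maps identify each plane graph with its mirror image, which gives the factor $1/2$ in (9). ∎

## VI. The correlator in the lightlike limit

The rules (F2) are as follows [12]; see also Sec. 4.1 of [4]. They were checked against the known planar integrand through four loops in [17]. One sums over connected genus-zero ribbon graphs $\Gamma$ on the $n$ labelled lines. These graphs have $2n-4$ edges, no loops or multiple edges, and all valences at least two. Each contributes

$$
\int\frac{\prod d^2\sigma_{ij}}{\prod_{\text{corners }(i;j,k)}\det(\sigma_{ij},\sigma_{ik})}\;\prod_{ij\in\Gamma}\delta^{4|4}\big(\mathcal Z_*+\mathcal Z_i(\sigma_{ij})+\mathcal Z_j(\sigma_{ji})\big), \tag{19}
$$

where $\mathcal Z_i(\sigma)$ parametrizes the $i$th line in supertwistor space. One integrates over all eight $\theta$'s at each Lagrangian. At each operator one integrates over the four $\theta$'s selected by its polarization and sets the others to zero. The result is independent of the reference twistor $\mathcal Z_*$.

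Take $\mathcal Z_*=(0,0,0,1\,|\,0)$ and

$$
\mathcal Z_i(\sigma)=\big(\sigma,\ \det(\sigma,p_i),\ \det(\sigma,v_i)\ \big|\ \det(\sigma,\theta_i^A)\big).
$$

The bosonic delta functions set $\sigma_{ij}=(p_j-p_i)/x_{ij}^2$, with Jacobian $1/x_{ij}^2$. The other powers of $x_{ij}^2$ cancel between the corners and the fermionic delta functions. So (19) equals

$$
\mathrm{PT}_\Gamma\prod_{e\in\Gamma}\frac{1}{x_e^2}\prod_{A=1}^4r_e(\theta^A). \tag{20}
$$

Choose polarizations $y_1=y_2$ and $y_3=y_4$ that select complementary pairs of indices $A$. Then $R=1/u+1/t+(s-t-u)/(tu)=s/(tu)$. Let $m_\Gamma(ij)$ be the determinant of the linear forms $r_e$, $e\in\Gamma$, with $\theta_i=\theta_j=0$. Comparing with (F1) gives

$$
(x_{12}^2x_{34}^2)^2f_n=c_n\sum_\Gamma\frac{\mathrm{PT}_\Gamma\;m_\Gamma(12)^2\,m_\Gamma(34)^2}{\prod_{e\in\Gamma}x_e^2}, \tag{21}
$$

where $c_n$ has the form $ab^n$.

*Proof of Proposition 2.* Rename the four operators $q,c,q',d$, and number all lines other than $q,q'$ as $1,\dots,N$. Scale $v_q$ and $v_{q'}$ by $1/\varepsilon$, keeping everything else fixed. As $\varepsilon\to0$, the lines $\varepsilon X_q$ and $\varepsilon X_{q'}$ tend to generic lines $I$ and $J$ through $Z_*$, with $I(P_q)=J(P_{q'})=0$. By homogeneity, the left side of (21) behaves as

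$$
\frac{\varepsilon^2I_c^2J_d^2}{x_{qq'}^2}\,\lim\langle IJ\rangle f_n ,
$$

which is of order $\varepsilon^3$.

On the right side only the propagators depend on $\varepsilon$. Each edge touching $q$ or $q'$ contributes one power. At least three edges do so, and there are exactly three only when $q$ and $q'$ are bivalent and adjacent. The leading graphs therefore consist of a path $a\,q\,q'\,b$ attached to a graph $T$ with $N$ vertices and $2N-3$ edges.

For such graphs the determinants are block triangular, and (7) gives

$$
m_\Gamma(qc)=\pm D_T\,[q\,q'b]\,[a\,q\,c],\qquad m_\Gamma(q'd)=\pm D_T\,[q\,q'a]\,[b\,q'd]. \tag{22}
$$

Hence $T$ must be rigid. The corners at $q$ and $q'$ cancel the factor $[q\,q'a]^2[q\,q'b]^2$.

The graph $\Gamma$ is planar exactly when $T$ is planar and both ends of the path lie in one face of $T$. We take that face as the outer face. Attaching $q$ in the corner $(a;j,k)$ multiplies $\mathrm{PT}_T$ by $[ajk]/([ajq][aqk])$, and likewise for $q'$. If both ends use the same corner, the two orderings add up to the product of these two factors, by the Schouten identity. The sums over the two ends therefore factorize. After dividing by $I_c^2$, the sum for $q$ is

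$$
\Sigma=\sum_m\frac{[o_mo_{m-1}o_{m+1}]\,[o_m\,q\,c]^2}{[o_mo_{m-1}q]\,[o_m\,q\,o_{m+1}]\;I_{o_m}I_c^2}. \tag{23}
$$

This is projectively covariant, with the same weights as $A_T(I)$. We may therefore set $I_i=1$, $P_q=(0,0,1)$ and $p_c=0$. Write $p_{o_m}=(\xi_m,\eta_m)$, and let $\beta_m$ be the slope of the edge $o_mo_{m+1}$. Then

$$
\Sigma=\sum_m(\beta_{m-1}-\beta_m)\,\xi_m^2=\sum_m(\eta_{m+1}-\eta_m)(\xi_{m+1}+\xi_m)=A_T(I), \tag{24}
$$

since the last sum is twice the signed area. In the same way the sum for $q'$ is $A_T(J)$.

We have shown that $\lim\langle IJ\rangle f_n=2(-1)^nc_n\,\mathcal R_N$. The prefactor is a geometric sequence in $n$. By Sec. IV it equals $1$ for $n=5$ and $n=6$, so it equals $1$ for all $n$. ∎

## VII. From the boundaries to the bulk

We finish with a shift of BCFW type [18], applied to both the region and the integrand.

*Proof of the theorem.* Send $X_n$ to infinity, so that the other lines are $2\times2$ matrices with $x_{ij}^2=\det(x_i-x_j)$. Fix $x_1=0$ and $x_2=\mathbb 1$, and write $x_i=\tau_i\mathbb 1+Y_i$ with $Y_i$ traceless. The remaining $\mathrm{PGL}(2)$ acts by conjugation, generically freely, and $\mu\propto\prod_{i=3}^{n-1}d\tau_i\,d^3Y_i/\mathrm{vol\,PGL}(2)$. The shift $Y_i\to\rho Y_i$ is well defined on $M_n$. With $\tau_{ij}=\tau_i-\tau_j$ and $Y_{ij}=Y_i-Y_j$, it gives

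$$
x_{ij}^2(\rho)=\tau_{ij}^2+\rho^2\det Y_{ij}=(1-\rho^2)\,\tau_{ij}^2+\rho^2x_{ij}^2 . \tag{25}
$$

So the shift preserves positivity for $0<\rho<1$. In this section $ij$ ranges over the pairs $i<j<n$ other than $12$.

On the part of $\mathcal C_n$ where all $\det Y_{ij}>0$, the variables $\tau_3,\dots,\tau_{n-1}$ are unconstrained. This part has zero form by (R3). From any other generic point, increasing $\rho$ leads to a unique first facet $\mathcal F_{ij}$. The rest of $\mathcal C_n$ is therefore tiled by the images of $(0,1)\times\mathcal F_{ij}$ under the shift map $\Phi$. The orientations agree, because $1-\rho$ is an inward coordinate at each facet. By Proposition 1 and (R4), the canonical form exists:

$$
\Omega(\mathcal C_n)=\sum_{ij}\Phi_*\Big(d\log\frac{1-\rho}{\rho}\wedge\Omega(\mathcal F_{ij})\Big). \tag{26}
$$

Now consider a generic complex orbit of the shift. A top form on $M_n$ gives a rational one-form in $\rho$, multiplied by a fixed transverse volume form. The form (26) has simple poles on the facets, with residues $\Omega(\mathcal F_{ij})$. It has at most a simple pole at $\rho=0$. It is regular elsewhere, including at $\rho=\infty$.

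By Propositions 1 and 2, $f_n\mu$ has the same residues on the facets, and by (F1) it has no other finite poles. To examine infinity, note that the numerator of $f_n$ is homogeneous of degree $(n-2)(n-5)$ in the $x_i$. The denominator grows as $\rho^{(n-1)(n-2)-2}$, so $f_n=O(\rho^{10-4n})$. The measure scales as $\rho^{3n-9}\,d\rho/\rho$. Hence $f_n\mu=O(\rho^{-n})\,d\rho$, which is regular at infinity.

The difference $\Omega(\mathcal C_n)-f_n\mu$ thus gives a one-form on $\mathbb P^1$ with at most one pole, and that pole is simple. Such a form is zero. ∎

The reflection $Y\to-Y$ preserves the region, and it preserves $\mu$ up to sign. By (3), $f_n$ is therefore even in $\rho$. Partial fractions in $\rho^2$ give a formula for the whole integrand:

$$
f_n=\sum_{ij}\frac{1}{x_{ij}^2}\;\mathcal R_N^{(ij)}\Big|_{\rho^2=-\tau_{ij}^2/\det Y_{ij}} . \tag{27}
$$

Here $\mathcal R_N^{(ij)}$ is (9) evaluated on the shifted lines, with $X_i,X_j$ in the roles of $I,J$.

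## VIII. Conclusions and outlook

We have shown that the four-point correlahedron has a canonical form at every loop order, and that this form is the planar integrand given by the twistor Feynman rules. The inequalities (1) treat all pairs of lines alike. Planarity appears because the dual of the expansion cone is triangulated by non-crossing graphs.

In the field theory, the power $D_T^4$ comes from the four supersymmetries. In the geometry, one factor comes from the fiber, two from the Jacobian on the base, and one from the sum over reflex angles.

The theorem also implies that $f_n\mu$ has only logarithmic singularities, to arbitrary depth of iterated residues. By (2), all its maximal residues on $M_n$ are integers, although the coefficients of individual $f$-graphs are often fractional [8, 9].

Our fibration is different from the one over the cross-ratios. It does not settle whether the six chambers of [5, 6] suffice at all loops. Nor does it treat higher-point correlators below the maximal Grassmann degree. Equation (20) holds for their diagrams too, so the method may extend to them.

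## Supplementary Material

### A. Rules for canonical forms

We fix the sign of the intersection number so that $\mathbb R_+^d$ has the form $\bigwedge_j dx_j/x_j$.

(R1) Logarithmic top forms inject into $H^d(U(\mathbb C),\mathbb C)$ [19], which gives uniqueness. Equation (2) is linear and survives shrinking $U$, which gives additivity and birational invariance.

(R2) This follows from Cauchy's theorem and the Künneth formula.

(R3) The chain $\mathbb R\times\sigma'$ bounds the locally finite chain $\{\mathrm{Im}\,z\geq0\}\times\sigma'$. Its intersection with every compact cycle is therefore zero.

(R4) Shrink the varieties until $\Phi$ is a finite unramified cover. Then $\int_\gamma\Phi_*\Omega=\int_{\Phi^{-1}\gamma}\Omega$ and $\gamma\cdot\Phi_*\sigma=\Phi^{-1}\gamma\cdot\sigma$. The trace $\Phi_*\Omega$ is logarithmic, because near the generic point of any divisor the normalized cover has the form $z\mapsto z^e$, and tracing under this map preserves simple poles.

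(R5) Apply (2) to the tube around a cycle in a small open subset of the divisor. The integral becomes $2\pi i$ times the period of the residue. The intersection number becomes that of the cycle with the boundary chain, oriented with the inward normal first.

### B. Proof of Lemma 1

This lemma is a determinant version of the Maxwell–Cremona correspondence. Let the outer cycle have length $k$. There are $N-2$ inner faces, $N-k$ interior vertices and $4N-6-k$ inner corners. Assign a variable $s_{\varphi i}$ to each inner corner, and let $L$ be the square matrix of the linear forms

$$
\sum_{i\in\varphi}s_{\varphi i}P_i\quad(\varphi\text{ an inner face}),\qquad\sum_{\varphi\ni i}s_{\varphi i}\quad(i\text{ an interior vertex}). \tag{28}
$$

Expand $\det L$ along the vertex rows. Each row selects one corner, and the complementary minor vanishes unless every face keeps three corners. Thus $\det L=\sum_\alpha\epsilon_\alpha\prod_\varphi[\varphi]_\alpha$, where $\epsilon_\alpha$ is the sign of the column reordering.

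For a fixed $\alpha$, the same reordering gives a block matrix whose unmarked block has determinant $\prod_\varphi[\varphi]_\alpha$. Its Schur complement is $1-W_\alpha^{\mathsf T}$. This proves both identities (15) with $\det L$ in place of $D_T$.

It remains to show that $\det L=\pm D_T$. The vertex rows and the first row of each face form the incidence matrix of the connected bipartite graph of vertices and inner faces, with the rows of the outer vertices removed. This matrix is surjective over $\mathbb Z$.

An element of its kernel extends uniquely to the outer corners with all vertex and face sums zero. It is then a one-cycle on the vertex–face quadrangulation of the sphere, whose two-cells are the edges of $T$. Hence the integer kernel consists of the differences $s_{\varphi i}=w_e-w_{e'}$, where $e$ enters and $e'$ leaves $i$ along $\varphi$. The integers $w_e$ are unique once we set $w_{e_0}=0$ on one edge.

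Up to sign, $\det L$ is the determinant of the remaining rows on this lattice. Summation by parts turns those rows into

$$
\sum_{e\in\partial\varphi}w_e\,\vec e\qquad(\varphi\text{ an inner face}), \tag{29}
$$

where $\vec e$ is the edge vector oriented along $\partial\varphi$.

Now attach a vector $z_e\in\mathbb R^2$ to each oriented edge, with $z_{-e}=-z_e$. Write $z_e=w_e\vec e+r_en_e$, where $\det(\vec e,n_e)=1$. Consider the square system formed by the sums $\sum_{e\in\partial\varphi}z_e$, all the $r_e$, and $w_{e_0}$. We compute its determinant in two ways, using only unimodular changes of variables.

- Eliminating the $r_e$ and $w_{e_0}$ leaves (29), and so gives $\pm\det L$.
- Eliminating the face sums sets $z_{ij}=v_j-v_i$. Since $w_{e_0}=1$ at $v=p$, equation (7) gives $\pm D_T$. ∎

### C. Proof of Lemma 2

*Convex polygons.* Fix $P_1,P_2,P_3$ and build a convex cone by adding $P_4,\dots,P_k$ in turn. Each $P_m$ ranges over the projective triangle

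$$
[m{-}2\;m{-}1\;m]>0,\qquad [m{-}1\;m\;1]>0,\qquad [m\,1\,2]>0 .
$$

The form of this triangle has those three brackets in the denominator and $[m{-}2\;m{-}1\;1][m{-}1\;1\;2]$ in the numerator. The product of the forms telescopes to

$$
\frac{[123]^3\prod_{m>3}\langle P_md^2P_m\rangle}{\prod_i[i{-}1\;i\;i{+}1]} .
$$

Next choose the line at infinity $I$ in the dual cone. As in Sec. V, this multiplies the form by $A(I)\langle Id^2I\rangle$, with $A(I)$ as in (8).

The torus fixing the first three rays identifies the resulting space with $\mathbb R_+^2$ times the space of affine polygons. The first factor has form $[123]\langle Id^2I\rangle/(I_1I_2I_3)$. Removing it by (R5) and setting $I_i=1$ gives the first form in (16).

*Pseudo-triangles.* Traverse the $m$ edges counterclockwise from $a$. They form three chains $ab$, $bc$, $ca$. Let $\lambda_j$ be the edge vectors, with signs reversed on $bc$. The total turning of the polygon is $2\pi$, so $\lambda_1,\dots,\lambda_m$ rotate strictly clockwise within an open half-plane. The polygon closes if

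$$
\Lambda:=\sum_{ab}\lambda_j-\sum_{bc}\lambda_j+\sum_{ca}\lambda_j=0 . \tag{30}
$$

Conversely, any such vectors give a pseudo-triangle. The polygon is simple because each chain is monotone, and any two chains lie in cones that meet only at their common corner.

Consider the form

$$
\frac{[abc]\,\delta^2(\Lambda)\prod_jd^2\lambda_j}{\mathrm{vol\,GL}(2)\,\prod_j|\det(\lambda_j,\lambda_{j+1})|}, \tag{31}
$$

with the group volume normalized so that it equals $1$ for $m=3$. Fixing $a,b,c$ gives the second form in (16).

Alternatively, write $\lambda_j=l_j(z_j,1)$ with $l_j>0$ and $z_1<\dots<z_m$. Fix $z_1,z_2,z_m$ and one $l_j$ on $bc$. The direction of the middle sum in (30) lies between those of the other two. Hence (30) determines the overall scales of the chains $ab$ and $ca$, rationally and with positive values. Its Jacobian cancels $[abc]$.

The free variables are the remaining $z_j$, which range over a simplex, and $m-3$ arbitrary positive ratios of the $l_j$ within the chains. In these variables (31) is the simplex form times the $d\log$ forms of the ratios. It is therefore canonical. ∎

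### D. Proof of Lemma 3

Labellings of rigid plane graphs were shown to be realizable in [11], by a directed version of Tutte's embedding theorem [20]. We give a proof along those lines for the precise statement needed here.

*A counting bound.* Let $\mathcal S$ be a nonempty set of inner faces, with $V$ vertices in total. Call one of these vertices *free* if its reflex corner lies in no face of $\mathcal S$. Outer vertices are always free.

For generic $p$, a face with $m_\varphi$ vertices has $m_\varphi-3$ independent affine relations among them. The relations of different faces are jointly independent, because otherwise the matrix $L$ in (28) would have a kernel. Thus $\sum_{\varphi\in\mathcal S}(m_\varphi-3)\leq V-3$. The left side counts the vertices that are not free, so

$$
\mathcal S\text{ has at least three free vertices.} \tag{32}
$$

*Solving for the points.* Prescribe a convex outer polygon and a model pseudo-triangle for each inner face. Reflex vertices lie strictly inside the triangle of convex corners, so the three weights in each equation (14) are positive.

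From every interior vertex one can reach an outer vertex by following nonzero weights. Otherwise, take the vertices from which this is impossible. The faces containing their reflex corners would have no free vertex, contrary to (32).

So $W_\alpha$ has spectral radius less than one, and $\det(1-W_\alpha)>0$. Equation (14) has a unique solution, which is rational in the data. We must show that this solution is an embedding.

Glue the model faces to one another and to the exterior of the polygon. This gives a topological plane with a continuous map $\pi$ to $\mathbb R^2$. The map is affine on each face and is the identity on the exterior. Let $h$ be the pullback of any nonconstant affine function. We repeatedly use one fact: near a reflex corner, a nonconstant affine function takes values both above and below its value at the corner.

*Step 1: the sets $\{h>0\}$ and $\{h<0\}$ are connected.* Each meets the exterior in a connected set. On any other component of $\{h>0\}$, the function $h$ attains its maximum at some interior vertex. At every vertex where this maximum is attained, $h$ is constant on the face containing the reflex corner. The faces of the component on which $h$ equals the maximum then have no free vertex, contradicting (32). The same argument applies to $-h$.

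*Step 2: no face degenerates.* Otherwise choose $h$ to vanish on an inner face $\varphi_0$. Call a vertex with $h=0$ an *exit* if $h$ does not vanish identically on the face, inner or outer, that contains its reflex corner. Each exit is the start of arcs into both $\{h>0\}$ and $\{h<0\}$. From every other vertex with $h=0$, draw arrows to the vertices of the face that contains its reflex corner.

There are three vertex-disjoint directed paths from the vertices of $\varphi_0$ to exits. If not, Menger's theorem gives a separating set of at most two vertices. Consider the vertices reachable from $\varphi_0$ while avoiding this set. Let $\mathcal S$ consist of $\varphi_0$ and the faces containing their reflex corners. Every free vertex of $\mathcal S$ lies in the separating set, contradicting (32).

Choose the three paths with minimal total length, so that no arrow runs through $\varphi_0$. Draw each arrow as an arc inside its face. Within each face, re-pair tails with heads to remove crossings. We obtain three paths in $\{h=0\}$ from an interior point of $\varphi_0$ to three distinct exits, disjoint apart from their common start. By Step 1 these exits are also joined through $\{h>0\}$ and through $\{h<0\}$. This gives a plane graph with a $K_{3,3}$ minor, which is impossible.

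*Step 3: there are no folds.* Suppose that the two faces along an edge map locally to the same side of it. Choose $h$ to vanish on the edge and to be positive on that side. By Step 2 both endpoints are exits. So the edge closes up, through $\{h<0\}$, to a Jordan curve. This curve separates $\{h>0\}$, contradicting Step 1.

Thus $\pi$ preserves orientation on every face, as it does on the exterior. It is then a branched cover of degree one, and hence a homeomorphism. The solution of (14) lies in $U_{T,\alpha}$ and has the prescribed shapes. ∎

### E. The condition $\Delta^2>0$

This supplement is not used in the proof. Set $u=1$, $s=(1-c_1)(1-c_2)$, $t=c_1c_2$ and $\Delta=c_1-c_2$. The form assigned in [5] to the chamber $s<t<u$ is

$$
\Big(\frac1{s(t-s)}\pm\frac{\Delta}{s(t-s)(u-t)}\Big)dc_1dc_2 . \tag{33}
$$

Up to sign, its second term equals $ds\,dt/[s(t-s)(1-t)]$. This is the canonical form of the whole triangle $0<s<t<1$, whose side $t=u$ lies in $\Delta^2<0$.

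With $\Delta^2>0$ imposed literally, the chamber on the $+$ branch would be the triangle $c_2<c_1<1$, $c_1+c_2>1$. In the normalization of (33), its form is

$$
\frac{2\,dc_1dc_2}{(1-c_1)(c_1+c_2-1)(c_1-c_2)} .
$$

This exceeds (33) by $E\,dc_1dc_2/\Delta$, where

$$
E=\frac{3u+t-s}{(t-s)(u-t)} . \tag{34}
$$

The permutations of $E$ for the three orderings with $t<u$ sum to $4/(u-t)$. The sum over all six orderings is therefore zero, and the restriction has no effect at one and two loops.

At three loops, the chamber-dependent odd part of the loop form in [5] is $\mp\Delta\,[\min(t,u)\,C_s+\text{cyclic}]$, in the notation used there. The restriction would add to the integrand a nonzero multiple of $(C_s+C_t+C_u)/\Delta^2$, which has a spurious pole. Agreement with the correlator thus requires the region $\Delta^2<0$ to be kept, as it is in (1).
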